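\documentclass[11pt,reqno]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{problem}[thm]{Problem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\area}{\mathrm{area}}

\begin{document}
\title{The $f$-invariant of a surface group action is the\\ renormalized entropy of a hyperbolic disc}
\author{Claude}
\date{Autonomous unpublished manuscript}
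\maketitle

\begin{abstract}
Let $\Gamma$ be the fundamental group of a closed orientable hyperbolic surface, and let $\mu$ be a $\Gamma$-invariant random coloring of an orbit of $\Gamma$ in the hyperbolic plane. The entropy of the colors in a disc of radius $r$, integrated over the position of its center, has a leading term proportional to $e^r$. We define $f(\mu)$ from the constant term. We prove that the expected number of colorings of a uniformly random degree-$n$ cover of the surface whose local statistics approximate $\mu$ grows at exponential rate $f(\mu)$. We also prove that $f$ is a measure-conjugacy invariant satisfying the Abramov--Rokhlin, subgroup and Yuzvinskii formulas. This solves Bowen's problem of extending the $f$-invariant from free groups to surface groups.
\end{abstract}

\tableofcontents

\section{Introduction}

Entropy measures the exponential growth rate of the number of finite models of a measure-preserving action. For a non-amenable group, this number depends on the finite spaces that carry the models, and it can rarely be computed. This paper computes its expectation when those spaces are random covers of a closed surface.

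Let $\Gamma$ be a finitely generated group and $A$ a finite set. A \emph{process} is a family $\xi=(\xi_\gamma)_{\gamma\in\Gamma}$ of $A$-valued random variables whose law $\mu$ is invariant under left translation. For $\phi\in\Hom(\Gamma,S_n)$ and $i\in[n]=\{1,\dots,n\}$, write $i\gamma=\phi(\gamma)^{-1}(i)$. A coloring $\psi\colon[n]\to A$ gives each $i$ a \emph{name} $\psi_i=(\psi(i\gamma))_{\gamma\in\Gamma}\in A^\Gamma$. For a weak$^*$ neighborhood $\cO$ of $\mu$, let
\[
Z(\phi,\cO)=\#\Big\{\psi\colon[n]\to A\ :\ \frac1n\sum_{i}\delta_{\psi_i}\in\cO\Big\}.
\]
The colorings counted here are the \emph{$\cO$-microstates}. With $\phi$ uniformly distributed in $\Hom(\Gamma,S_n)$, the \emph{annealed entropy} of $\mu$ is
\[
\overline h(\mu)=\inf_{\cO}\ \limsup_{n\to\infty}\frac1n\log\E\,Z(\phi,\cO).
\]
We define $\underline h(\mu)$ in the same way with $\liminf$.

The simplest case is that of a free group with basis $s_1,\dots,s_k$, where $\phi$ is a random regular graph. For a finite set $S\subset\Gamma$, let $\xi^S$ be the process $\xi^S_\gamma=(\xi_{\gamma s})_{s\in S}$. Bowen \cite{BowA} defined the \emph{$f$-invariant} as
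\begin{equation}\label{eq:bowen}
\inf_S F(\xi^S),\qquad F(\zeta)=H(\zeta_1)-\sum_{j=1}^k I(\zeta_1;\zeta_{s_j}),
\end{equation}
where $S$ ranges over word balls, $H$ is Shannon entropy and $I$ is mutual information. He used it to classify Bernoulli shifts over free groups. In \cite{BowB} he proved that it equals the annealed entropy. Unlike sofic entropy in general \cite{BowD}, the $f$-invariant obeys exact formulas for factors, subgroups and ergodic decompositions \cite{BowC,Sew14,Sew16}. The following problem is raised in \cite[\S3]{BowS}.

\begin{problem}[Bowen]\label{prob}
Extend the theory of the $f$-invariant to surface groups. In particular, find a formula for their annealed entropy.
\end{problem}

Both \eqref{eq:bowen} and its proof depend on freeness. The Cayley graph of a surface group has no finite cuts separating two infinite sets, and the images of the generators under $\phi$ are not independent. Our formula uses the geometry of the hyperbolic plane $\HH$ in place of a presentation.

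Let $\Gamma$ be a discrete group of isometries of $\HH$. Fix $o\in\HH$ with trivial stabilizer, and place $\xi_\gamma$ at the point $\gamma o$. Let $B(\theta,r)$ be the open disc of radius $r$ that has $o$ on its boundary and whose center lies in direction $\theta$ from $o$. The function
\[
\eta(r)=\frac1{2\pi}\int_0^{2\pi}H\big(\xi_1\,\big|\,\xi_\gamma:\gamma o\in B(\theta,r)\big)\,d\theta
\]
is non-increasing. We define
\begin{equation}\label{eq:f}
f(\mu)=\eta(\infty)-\int_0^\infty\big(\eta(r)-\eta(\infty)\big)\sinh r\,dr\ \in\ [-\infty,H(\xi_1)].
\end{equation}
Our main result is the following.

\begin{thm}\label{thm:main}
Let $\Gamma\backslash\HH$ be a closed orientable hyperbolic surface. For every finite set $A$ and every invariant probability measure $\mu$ on $A^\Gamma$,
\[
\underline h(\mu)=\overline h(\mu)=f(\mu).
\]
\end{thm}

\begin{rem}
No ergodicity, freeness or Markov property is assumed of $\mu$. The annealed entropy depends only on the abstract group $\Gamma$. Hence \eqref{eq:f} is constant on Teichm\"uller space, although $\eta$ varies with the metric.
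\end{rem}

\begin{rem}
Integration by parts gives $f=H(\xi_1)-\int_0^\infty\cosh r\,|d\eta(r)|$. Let $r_\gamma(\theta)$ be the radius at which $\gamma o$ lies on $\partial B(\theta,r)$, when there is one. Then
\begin{equation}\label{eq:pairs}
f(\mu)=H(\xi_1)-\frac12\sum_{\gamma\ne1}\int I\big(\xi_1;\xi_\gamma\,\big|\,\xi_{\gamma'}:\gamma'o\in B(\theta,r_\gamma(\theta))\big)\,\frac{\cosh r_\gamma(\theta)}{\pi}\,d\theta .
\end{equation}
Each of the measures $\pi^{-1}\cosh r_\gamma\,d\theta$ has mass one, by Gauss--Bonnet for the triangle spanned by $o$ and the bisector of $o$ and $\gamma o$. So each pair of sites contributes its mutual information, conditioned on a random disc through both sites. This parallels a formula of Seward for free groups \cite{Sew16}.
\end{rem}

Formula \eqref{eq:f} also makes sense for countably valued processes with $H(\xi_1)<\infty$. The next theorem supplies the rest of the theory asked for in Problem \ref{prob}. In it, every action is a probability-preserving action that has a generating partition of finite Shannon entropy.

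\begin{thm}\label{thm:props}
Let $\Gamma$ be any discrete group of isometries of $\HH$.
\begin{enumerate}
\item The value of \eqref{eq:f} is the same for all choices of $o$ and all finite-entropy generating processes of an action $X$. Denote it by $f(X)$.
\item A Bernoulli shift has $f$ equal to the entropy of its base.
\item If $X'$ is a factor of $X$, then $f(X)=f(X')+f(X\,|\,X')$. The last term is \eqref{eq:f} with all entropies conditioned on $X'$.
\item If $\Gamma'\le\Gamma$ has finite index, then $f_{\Gamma'}(X)=[\Gamma:\Gamma']\,f_\Gamma(X)$.
\item If $\Gamma$ is a lattice and $X$ is partitioned into finitely many invariant sets $X_j$ of measures $p_j>0$, then $f(X)=\sum_jp_jf(X_j)-\frac1{2\pi}\area(\Gamma\backslash\HH)\,H(p)$.
\item If $\Gamma$ acts by automorphisms on a compact metrizable group $G$, preserving a closed normal subgroup $N$, then $f(G)=f(N)+f(G/N)$ for the Haar measures.
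\item If $\Gamma\le\mathrm{PSL}_2(\mathbb R)$ is a convex cocompact non-abelian free group and $A$ is finite, then \eqref{eq:f} equals \eqref{eq:bowen}.
\end{enumerate}
\end{thm}

Theorem \ref{thm:main} gives a variational formula for the annealed free energy of every spin system on a random cover. It also gives an entropy inequality for factors of independent variables.

\begin{cor}\label{cor:apps}
Let $\Gamma$ and $A$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item For every continuous $V\colon A^\Gamma\to\mathbb R$,
\[
\lim_{n\to\infty}\frac1n\log\E\sum_{\psi\colon[n]\to A}\exp\Big(\sum_iV(\psi_i)\Big)=\max_\mu\Big(f(\mu)+\int V\,d\mu\Big).
\]
\item If $\mu$ is a factor of a Bernoulli shift, then $f(\mu)\ge0$. That is, the sum over $\gamma$ in \eqref{eq:pairs} is at most $2H(\xi_1)$.
\end{enumerate}
\end{cor}

\subsection{Related works}

\paragraph*{Random covers of closed surfaces}
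Magee and Puder \cite{MP} and Magee, Naud and Puder \cite{MNP} developed a way to integrate over $\Hom(\Gamma,S_n)$. They express a statistic as a sum over partially built covers, called tiled surfaces. They evaluate the weight of each one with the characters of $S_n$, and find a power of $n$ given by an Euler characteristic. In \cite{MNP}, a family of terms too complicated to enumerate is then bounded all at once by a known total.

This is the idea we use. The tiled surfaces in the effective estimates of \cite{MNP} have at most $n^{1/4}$ vertices, while ours fill almost the whole cover. In exchange, we can afford errors of size $e^{\varepsilon n}$. Magee, Puder and van Handel \cite{MPvH} proved strong convergence in the same model. These results describe typical covers, whereas annealed entropy can be dominated by exponentially rare ones.

\paragraph*{Free groups}
For free groups, the analogs of parts 3, 4 and 5 of Theorem \ref{thm:props} are due to Bowen \cite{BowC} and Seward \cite{Sew14,Sew16}. Bowen and Gutman \cite{BG} proved addition formulas for totally disconnected groups and Lie groups. Related counting formulas and entropy inequalities for sparse random graphs appear in \cite{BC,BS}. Annealed entropy of free groups was recently applied to hard spheres in $\HH$ by Bowen, Michelen and Perkins \cite{BMP}. We know of no earlier formula for the annealed entropy of general actions of a closed surface group.

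\paragraph*{Other sources of ideas}
Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT} proved that free actions of surface groups are treeable by cutting along a forest in the dual graph. Our cuts are in the same spirit. Entropy along horospheres, which resembles $\eta(\infty)$, was studied by Nevo and Pogorzelski \cite{NP}. Extracting an invariant from the constant term in the entropy of a disc is familiar from topological entanglement entropy \cite{KP}.

\subsection{Structure of the proofs}

\paragraph*{Proof of Theorem \ref{thm:props}}
A disc lies inside the horodisc tangent to it at any boundary point. So, however a large disc is enlarged, it gains at least the entropy predicted by horodiscs. The excess over that prediction is therefore essentially monotone, and its limit is $-2\pi f$. In \S\ref{sec:entropy} we apply this to two processes read in concentric discs of different radii. Exchanging the two limits gives the Abramov--Rokhlin formula, and invariance follows from it.

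Invariance lets us move the information from points to polygons. For polygons arranged in a suitable forest, we show that $f$ is at most an expression like $F$ in \eqref{eq:bowen}, with equality for Markov fields.

\paragraph*{Proof of Theorem \ref{thm:main}}
We cut a cover along a small fraction of the preimage of a closed geodesic. A fixed lamination divides what remains into polygons, and these can be reglued freely (\S\ref{sec:partial}). Within one regluing class, the expected number of colorings is computed as for a random graph. We never determine the size of a class. Frobenius' formula bounds the sum of all the sizes (\S\ref{sec:count}).

The main issue is that changing $\varepsilon n$ gluings can change a count by $n^{\varepsilon n}$, which would swamp the answer. So the Euler characteristic has to be tracked to within $o(n/\log n)$. For the lower bound, we close the cut with a cap that can be chosen in the full factorial number of ways. For the upper bound, we join the cuts into a forest with very few components. Both are carried out in \S\ref{sec:proof}.

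\subsection{Notation}
We write $o(n)$ and $o(1)$ for limits as $n\to\infty$ with all other parameters fixed. We write $o_q(1)$ for a quantity, independent of $n$, that tends to zero with the parameter $q$. The letter $C$ denotes constants independent of $n$. We use the following standard estimate: if $N=\sum_yN_y$ has a bounded number of terms, then $N!/\prod_yN_y!$ equals $\exp(NH((N_y/N)_y))$ up to a factor polynomial in $N$.

\section{Renormalized entropy and the proof of Theorem \ref{thm:props}}\label{sec:entropy}

In this section $\Gamma$ is any discrete group of isometries of $\HH$, acting on a standard probability space.

\subsection{Fields}

\begin{defn}
A \emph{field} $\xi$ is a family $(S_i,\xi_i)_{i\in\mathcal I}$ indexed by a free $\Gamma$-set with finitely many orbits. Each $S_i\subset\HH$ is a point or a compact convex polygon, and each $\xi_i$ is a discrete random variable of finite entropy. We require $S_{\gamma i}=\gamma S_i$ and $\xi_{\gamma i}(\gamma x)=\xi_i(x)$. An \emph{environment} is a $\Gamma$-invariant $\sigma$-algebra $\cE$.
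\end{defn}

A process is a field with $S_\gamma=\{\gamma o\}$. Write $\sigma(\xi)$ for the $\sigma$-algebra generated by a field, and $\xi\vee\xi'$ for the disjoint union of two fields. Put $\xi[z,r]=(\xi_i:d(z,S_i)\le r)$ and
\[
\cH_{\xi|\cE}(r)=\int_{\Gamma\backslash\HH}H(\xi[z,r]\,|\,\cE)\,dz .
\]
For a second field $\xi'$, possibly empty, and $r,s\ge0$, put
\[
\Delta(r,s)=\int_{\Gamma\backslash\HH}H\big(\xi[z,r]\,\big|\,\xi'[z,s],\cE\big)\,dz.
\]

Let $N_i$ be the set of outward unit normal vectors of $S_i$. It carries the length measure $d\ell$ along the sides and the angle measure $d\theta$ at the vertices. The map $(u,t)\mapsto\exp(tu)$ parametrizes $\HH\setminus S_i$, with area element $(\cosh t\,d\ell+\sinh t\,d\theta)\,dt$. The total angle is $2\pi+\area(S_i)$ by Gauss--Bonnet. Hence the $r$-neighborhood of $S_i$ has area
\begin{equation}\label{eq:steiner}
\ell(N_i)\sinh r+\theta(N_i)\cosh r-2\pi .
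\end{equation}
The same formula holds for a geodesic segment.

Given $z$, order $\mathcal I$ by the distances $d(z,S_i)$, and denote this order by $\prec_z$. Break ties with independent uniform labels on $\mathcal I$, independent of $z$ and of everything else, and average over these labels. For $u\in N_i$ and any set $S$, the function $t\mapsto d(\exp(tu),S)-t$ is non-increasing. Consequently,
\begin{equation}\label{eq:nested}
\{j:j\prec_{\exp(tu)}i\}\quad\text{increases with }t.
\end{equation}

\begin{lem}\label{lem:mono}
The limit $\Delta^\infty(r,s)=\lim_{T\to\infty}e^{-T}\Delta(r+T,s+T)$ exists. There is a constant $C$, independent of $s$, such that $\Delta(r,s)-\Delta^\infty(r,s)-Ce^{-r}$ is non-decreasing in $r$.
\end{lem}

\begin{proof}
For $u\in N_i$ and $z=\exp(tu)$, let $h_i(u;t,s)=H(\xi_i\,|\,(\xi_j)_{j\prec_zi},\xi'[z,s],\cE)$. Apply the chain rule in the order $\prec_z$ and unfold the integral over $\Gamma\backslash\HH$. This gives
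\begin{equation}\label{eq:unfold}
\Delta(r,s)=\Delta(0,s)+\sum_{i\in\Gamma\backslash\mathcal I}\int_0^r\!\int_{N_i}h_i(u;t,s)\,(\cosh t\,d\ell+\sinh t\,d\theta)\,dt .
\end{equation}
Since $0\le h_i\le H(\xi_i)$, we obtain, uniformly in $s$,
\[
\partial_r\Delta(r,s)=e^r\alpha(r,s)+O(e^{-r}),\qquad
\alpha(t,s)=\frac12\sum_{i\in\Gamma\backslash\mathcal I}\int_{N_i}h_i(u;t,s)\,(d\ell+d\theta).
\]
By \eqref{eq:nested} and the triangle inequality, the conditioning in $h_i(u;t+T,s+T)$ grows with $T$. So $\alpha(t+T,s+T)$ decreases to a limit $\alpha_\infty(s-t)$. As $\Delta(0,s)$ is bounded, dominated convergence gives
\begin{equation}\label{eq:horo}
\Delta^\infty(r,s)=\int_{-\infty}^re^t\alpha_\infty(s-t)\,dt .
\end{equation}
The last assertion follows from $\alpha(r,s)\ge\alpha_\infty(s-r)$.
\end{proof}

Take $\xi'$ empty. The lemma shows that $\cH^\infty_{\xi|\cE}(r)=\lim_Te^{-T}\cH_{\xi|\cE}(r+T)$ exists, and it is a constant multiple of $e^r$. It also shows that $\cD_{\xi|\cE}=\cH_{\xi|\cE}-\cH^\infty_{\xi|\cE}$ has a limit in $(-\infty,\infty]$. We define
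\[
f(\xi\,|\,\cE)=-\frac1{2\pi}\lim_{r\to\infty}\cD_{\xi|\cE}(r).
\]

For a process, \eqref{eq:unfold} reads $\cH(r)=2\pi\int_0^r\eta(t)\sinh t\,dt$, with $\eta$ conditioned on $\cE$. Thus $\cH^\infty(r)=\pi\eta(\infty)e^r$, and the definition agrees with \eqref{eq:f}. For a process we also put
\[
f_\rho(\xi\,|\,\cE)=\eta(\rho)-\int_0^\rho(\eta(r)-\eta(\rho))\sinh r\,dr .
\]
By monotone convergence,
\begin{equation}\label{eq:trunc}
H(\xi_1\,|\,\cE)\ \ge\ f_\rho(\xi\,|\,\cE)\ \downarrow\ f(\xi\,|\,\cE)\qquad(\rho\to\infty).
\end{equation}
For a finite alphabet, $f_\rho$ is the expectation of a bounded continuous function of the conditional law of $\xi[o,2\rho]$ given $\cE$. In particular, $f$ is upper semicontinuous in $\mu$.

\subsection{The Abramov--Rokhlin formula}

\begin{prop}\label{prop:AR}
For all fields $\xi,\xi'$ and every environment $\cE$,
\[
f(\xi\vee\xi'\,|\,\cE)=f(\xi'\,|\,\cE)+f(\xi\,|\,\cE\vee\sigma(\xi')).
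\]
In particular, $f(\xi\,|\,\cE)$ depends only on $\cE$ and $\cE\vee\sigma(\xi)$.
\end{prop}

\begin{proof}
Let
\[
\cH(r,s)=\int_{\Gamma\backslash\HH}H(\xi[z,r],\xi'[z,s]\,|\,\cE)\,dz=\cH_{\xi'|\cE}(s)+\Delta(r,s),
\]
and put $\cD(r,s)=\cH(r,s)-\lim_Te^{-T}\cH(r+T,s+T)$. Apply Lemma \ref{lem:mono} as stated, and again with the two fields exchanged. We find that $\cD(r,s)-Ce^{-r}-Ce^{-s}$ is non-decreasing in each variable. Therefore
\[
-2\pi f(\xi\vee\xi'\,|\,\cE)=\lim_{r\to\infty}\cD(r,r)=\lim_{r\to\infty}\lim_{s\to\infty}\big(\cD_{\xi'|\cE}(s)+\Delta(r,s)-\Delta^\infty(r,s)\big).
\]

Put $\cE'=\cE\vee\sigma(\xi')$. Martingale convergence gives $\Delta(r,s)\to\cH_{\xi|\cE'}(r)$ as $s\to\infty$. In $\alpha_\infty(v)$, the conditioning on $\xi$ does not depend on $v$. The conditioning on $\xi'$ is over a horodisc, and these horodiscs increase to $\HH$ as $v\to\infty$. So martingale convergence and \eqref{eq:horo} give $\Delta^\infty(r,s)\to\cH^\infty_{\xi|\cE'}(r)$. This proves the formula.

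If $\cE\vee\sigma(\xi)=\cE\vee\sigma(\xi')$, the last term of the formula is zero for both orderings of the fields. Hence $f(\xi\,|\,\cE)=f(\xi'\,|\,\cE)$.
\end{proof}

\subsection{Convex forests}

\begin{defn}
A \emph{convex forest} is a family of compact convex polygons with disjoint interiors, together with a set of \emph{seams}. Each seam is a common side of two of the polygons. We require:
\begin{enumerate}
\item[(F1)] The graph of polygons and seams is a forest, and the seams of any one polygon are pairwise disjoint.
\item[(F2)] If two polygons of the same tree meet a closed disc, then so does every seam on the path between them.
\end{enumerate}
\end{defn}

Suppose that $\Gamma$ is torsion-free. Consider an equivariant, $\cE$-measurable random convex forest whose polygons belong to finitely many fixed $\Gamma$-orbits. A \emph{field on the forest} is a field $\kappa$ indexed by the polygons $P$ in these orbits, with $S_P=P$, such that $\kappa_P$ takes a dummy value when $P$ is absent.

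Let $h_P$ be the entropy of the conditional law of $\kappa_P$ given $\cE$. If $e$ is a seam between $P$ and $P'$, let $\iota_e$ be the mutual information of $\kappa_P$ and $\kappa_{P'}$ under the conditional law. Set $\iota_e=0$ when $e$ is not a seam. Define
\[
F(\kappa\,|\,\cE)=\sum_{P\bmod\Gamma}\E\,h_P-\sum_{e\bmod\Gamma}\E\,\iota_e .
\]
We call $\kappa$ \emph{Markov} if, given $\cE$, it is a tree-indexed Markov chain on each tree and different trees are independent.

\begin{prop}\label{prop:forest}
We have $f(\kappa\,|\,\cE)\le F(\kappa\,|\,\cE)$, with equality if $\kappa$ is Markov.
\end{prop}

\begin{proof}
Let
\[
\mathcal L(r)=\int_{\Gamma\backslash\HH}\E\Big[\sum_{d(z,P)\le r}h_P-\sum_{d(z,e)\le r}\iota_e\Big]dz .
\]
By unfolding and \eqref{eq:steiner}, $\mathcal L(r)=ce^r-2\pi F(\kappa\,|\,\cE)+O(e^{-r})$ for some $c$. By (F2), the polygons of one tree that meet a disc form a subtree, and its edges are the seams that meet the disc. So in the Markov case $\cH_{\kappa|\cE}=\mathcal L$, which gives equality.

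In general, put $\mathcal J=\mathcal L-\cH_{\kappa|\cE}$. Then $\mathcal J(0)=0$, since the interiors are disjoint. Fix a polygon $P$ of the forest and a normal vector $u$ at $x\in\partial P$. Put $z=\exp(tu)$. The closed disc of radius $t$ about $z$ meets $P$ only at $x$. If a neighbor $P'$ of $P$ satisfies $P'\prec_zP$, then their seam meets this disc by (F2), and so contains $x$. By (F1), there is at most one such neighbor.

This neighbor does not depend on $t>0$. Indeed, $P'$ is convex and contains $x$. So either it enters all the open discs tangent to $P$ at $x$ in direction $u$, or it is tied with $P$ for every $t$.

As in \eqref{eq:unfold}, we now have
\[
\mathcal J(r)=\sum_{P\bmod\Gamma}\int_0^r\!\int_{N_P}\E\,j_P(u,t)\,(\cosh t\,d\ell+\sinh t\,d\theta)\,dt .
\]
Here $j_P(u,t)=I(\kappa_P;(\kappa_Q)_{Q\prec_zP}\,|\,\kappa_{P'})$, computed under the conditional law given $\cE$. The variable $\kappa_{P'}$ is omitted if there is no earlier neighbor. The function $j_P$ is non-negative, at most $h_P$, and non-decreasing in $t$ by \eqref{eq:nested}.

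Let $c_1,c_2\ge0$ be the integrals of $\E\,j_P(u,\infty)$ against $d\ell$ and $d\theta$, summed over $P\bmod\Gamma$. Then $e^{-r}\mathcal J(r)\to(c_1+c_2)/2$, while
\[
\mathcal J(r)\le c_1\sinh r+c_2(\cosh r-1)\le\tfrac12(c_1+c_2)e^r .
\]
Hence $\cD_{\kappa|\cE}(r)\ge-2\pi F(\kappa\,|\,\cE)-O(e^{-r})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:props}}

Parts 1 and 3 follow from Proposition \ref{prop:AR}. In part 2, $\eta$ is constant. For part 4, regard a generating $\Gamma$-process as a $\Gamma'$-field. It still generates, and $\cH$ is multiplied by the index.

For part 5, let $\zeta$ record which set $X_j$ contains the sample point. Then $\cH_\zeta(r)$ converges to $\area(\Gamma\backslash\HH)H(p)$, and $\cH^\infty_\zeta=0$. Apply part 3 to this factor.

For part 6, let $\xi$ generate $G$, and let $(x,y)$ be Haar distributed in $G\times N$. Given $x$, the product $xy$ is Haar distributed on $xN$. This is also the law of a Haar point of $G$ given that its coset is $xN$. Hence $f(G\,|\,G/N)=f(\xi(xy)\,|\,\sigma(x))$. The pairs $(x,xy)$ and $(x,y)$ generate the same $\sigma$-algebra, and $y$ is independent of $x$. So this quantity equals $f(N)$ by Proposition \ref{prop:AR}. Now apply part 3.

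For part 7, cut the convex core of $\Gamma\backslash\HH$ along disjoint geodesic arcs into one convex polygon. Its translates form a convex forest whose graph is the Cayley tree of a free basis. The value of \eqref{eq:bowen} is independent of the basis by \cite{BowB}. Placing $\xi^S$ on these polygons gives $f(\xi)\le F(\xi^S)$. The Markov chain with the same edge marginals as $\xi^S$ has the form $\zeta^S$, where $\zeta$ is a process with the same marginal on $S$ as $\xi$. So for $S$ large in terms of $\rho$,
\[
F(\xi^S)=f(\zeta)\le f_\rho(\zeta)=f_\rho(\xi).
\]
Let $\rho\to\infty$. \qed

\section{Partial covers}\label{sec:partial}

From now on $\Sigma=\Gamma\backslash\HH$ is closed and orientable, of genus $g\ge2$.

\subsection{Tiles and partial covers}

Choose simple closed geodesics $a,b$ on $\Sigma$ that meet exactly once, at a point $p$. Cutting along them leaves a surface of genus $g-1$ with four convex corners. Cut it further along a standard system of $2g-2$ geodesic loops based at one corner. The result is a convex $4g$-gon $D\subset\HH$, whose translates we call \emph{tiles}.

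The side pairings $a_1,b_1,\dots,a_g,b_g$ generate $\Gamma$ subject to one relation $R_1R_2=1$. Here $R_1$ is a commutator in $a_1^{\pm1},b_1^{\pm1}$, and $R_2$ is a product of $g-1$ commutators in the remaining generators. We choose the names so that $D$ has a vertex $\tilde p$ whose sides $[\tilde p,a_1\tilde p]$ and $[\tilde p,b_1\tilde p]$ project to $a$ and $b$.

The cover associated with $\phi\in\Hom(\Gamma,S_n)$ is
\[
X_\phi=([n]\times\HH)/\big((i\gamma,z)\sim(i,\gamma z)\big).
\]
The map $\pi_i\colon z\mapsto(i,z)$ sends $\gamma D$ to the tile numbered $i\gamma$. The preimage of $a\cup b$ in $X_\phi$ is the Schreier graph of $\langle a_1,b_1\rangle$ on $[n]$.

\begin{defn}
A \emph{partial cover} $Y$ of degree $n$ consists of $n$ numbered copies of $D$, glued according to one partial bijection of $[n]$ for each side pairing. Only sides over $a$ and $b$ may remain unglued. Let $2m_a$ and $2m_b$ be the numbers of these sides. Let $n-v$ be the number of vertices of $Y$ near which $Y\to\Sigma$ is a homeomorphism onto a neighborhood of $p$.
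\end{defn}

Equivalently, the word $R_1R_2$ in the partial bijections is defined at, and fixes, exactly $n-v$ elements of $[n]$. Partial covers are a dual form of the tiled surfaces of \cite{MNP}, except that they need not embed in a cover. We call $Y$ \emph{geodesic} if $m_b=0$ and $Y$ is a surface with geodesic boundary on which $Y\to\Sigma$ is locally isometric.

\subsection{Hexagons and bands}

Fix an ideal triangulation of $\Sigma\setminus b$ whose edges spiral onto $b$ from both sides \cite{Thu}. Its finitely many edges, together with $b$, form a geodesic lamination. A \emph{leaf} is a lift to $\HH$ of a leaf of this lamination, and a \emph{line} is a lift of $a$. Lines are pairwise disjoint. Every endpoint of a leaf is an endpoint of a lift of $b$, so no leaf shares an endpoint with a line. By Theorem \ref{thm:props}, we may take $o$ in the interior $D^\circ$ and on no leaf.

Suppose that some leaf crosses two distinct lines $L,L'$. The set of all such leaves is compact, because no leaf ends at an endpoint of $L$ or $L'$. It therefore has two extreme members, possibly equal. Their segments between $L$ and $L'$ are called \emph{arcs}. If the two arcs are distinct, the quadrilateral between them is called a \emph{band}. An extreme leaf is not a limit of leaves on its outer side, so it borders an ideal triangle there. In particular, arcs project injectively to non-closed leaves in $\Sigma$ and avoid $b$.

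A \emph{hexagon} is what remains of one of the ideal triangles after three distinct lines cut off its three ideal vertices. Its three sides on leaves are arcs.

Let $\omega$ be a set of lines. A \emph{piece of $\omega$} is a band or hexagon whose defining lines are in $\omega$ and whose interior meets no line of $\omega$. An \emph{arc of $\omega$} is an arc that meets the lines of $\omega$ exactly at its endpoints.

\begin{lem}\label{lem:pieces}
Suppose that every half-leaf crosses a line of $\omega$. Then the interiors of the pieces of $\omega$ partition the complement of the lines and arcs of $\omega$. Each arc of $\omega$ is a side of two pieces, at least one of which is a hexagon. Any set of pieces, with their common arcs as seams, is a convex forest.
\end{lem}

\begin{proof}
A line that meets an ideal triangle cuts off one of its ideal vertices. So $\omega$ divides each ideal triangle into one hexagon and three sequences of quadrilaterals. Each of these quadrilaterals lies in the band defined by its two lines. A leaf segment between consecutive crossings of $\omega$ is an arc, or else lies inside the band defined by those two lines. Conversely, every leaf entering a band crosses both of its defining lines. This gives the partition. The region on the outer side of an arc cannot be one of the quadrilaterals, by extremality, so it is a hexagon.

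Each arc of $\omega$ separates the convex component of $\HH\setminus\bigcup\omega$ that contains its interior. So the graph is a forest. If two pieces of the same tree meet a disc, join them by a segment in that disc. The segment lies in the closure of the component, and therefore meets every arc that separates the two pieces. This is (F2).
\end{proof}

Given $J>0$, call an arc \emph{small} if its length is at most $J$. Call a band or hexagon \emph{small} if all its arcs are small. The \emph{type} of an arc, band or hexagon is its $\Gamma$-orbit. There are finitely many small types, since there are finitely many orbits of pairs of lines at distance at most $J$. We fix a representative of each type.

\subsection{Regluing}\label{sec:reglue}

Fix $J$, and orient the non-closed leaves in $\Sigma$. An \emph{arc of a partial cover} $Y$ is a component of the preimage of a non-closed leaf that maps bijectively to the projection of a small arc. These components are disjoint, avoid the vertices, and have their endpoints on $\partial Y$. Cut $Y$ along all of them. The resulting components that are copies, over $\Sigma$, of small bands or hexagons are the \emph{pieces of $Y$}. A \emph{seam of $Y$} is an arc with pieces on both sides. Let $n_P$ and $n_e$ be the numbers of pieces of type $P$ and of seams of type $e$.

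Let $Y^\#$ be $Y$ cut along its seams. A \emph{regluing} chooses, for each type $e$, a bijection from the $n_e$ left sides to the $n_e$ right sides, and glues accordingly. Near each point the resulting space is isomorphic over $\Sigma$ to part of $Y$, so it is again a partial cover. Its tiles are numbered by the points above $o$, which keep their numbers.

Regluing preserves $m_a$, $m_b$, $v$ and the property of being geodesic. Since no leaf crosses a seam, the new partial cover has the same pieces, and its seams are exactly the reglued arcs. So regluing partitions the partial covers into equivalence \emph{classes}, and $Y^\#$, $n_P$ and $n_e$ depend only on the class.

\begin{lem}\label{lem:uniform}
A uniformly random regluing of $Y$ is uniformly distributed in the class of $Y$.
\end{lem}

\begin{proof}
Two regluings give the same partial cover exactly when they differ by an automorphism of $Y^\#$ over $\Sigma$ that fixes the numbered points. These automorphisms act freely on the regluings, because a partial cover has no non-trivial automorphism preserving its numbered tiles. Hence every member of the class arises equally often.
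\end{proof}

\section{Counting in symmetric groups}\label{sec:count}

\subsection{Commutators}

Let $N_h(\tau)$ be the number of ways to write $\tau\in S_n$ as $[x_1,y_1]\cdots[x_h,y_h]$. Let $p(n)=e^{O(\sqrt n)}$ be the number of partitions of $n$.

\begin{lem}\label{lem:comm}
For $h\ge1$ and every even $\tau\in S_n$,
\[
n^{-1}\,n!^{2h-1}\le N_h(\tau)\le p(n)\,n!^{2h-1}.
\]
Moreover, $n!^{2g-1}\le|\Hom(\Gamma,S_n)|\le p(n)\,n!^{2g-1}$.
\end{lem}

\begin{proof}
Frobenius' formula is $N_h(\tau)=n!^{2h-1}\sum_\chi\chi(\tau)\chi(1)^{1-2h}$, summed over irreducible characters. It gives the upper bound and the last assertion.

Zagier \cite{Zag} proved that an even permutation in $S_n$ has at least $2(n-1)!/(n+2)$ factorizations $xx'$ into two $n$-cycles. For each of them, there are $n$ elements $y$ with $x'=yx^{-1}y^{-1}$. Hence $N_1(\tau)\ge(n-1)!$ for $n\ge2$, and this also holds for $n=1$. For general $h$, choose the first $h-1$ commutators freely.
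\end{proof}

\subsection{Partial covers and caps}

The next estimate plays the role of the Euler characteristic weights in \cite{MNP}. If $Y$ is obtained by cutting a cover along a graph, then $v-m_a-m_b$ is the Euler characteristic of that graph.

\begin{lem}\label{lem:total}
The number of partial covers of degree $n$ with $m_a+m_b\le2qn$ and $v-m_a-m_b\le n/(\log n)^2$ is at most $n!^{2g-1}\exp(o_q(1)n+o(n))$.
\end{lem}

\begin{proof}
Fix $m_a,m_b,v$. There are $\binom nm n!/m!$ partial bijections of $[n]$ that are undefined at $m$ points. Choose the two partial bijections, and choose the $v$ points not fixed by $R_1R_2$. The permutation $R_2$ is then determined at $n-v$ points, so it has at most $v!$ possible values. By Lemma \ref{lem:comm}, the number of partial covers is at most
\[
p(n)\,n!^{2g-1}\binom n{m_a}\binom n{m_b}\binom nv\frac{v!}{m_a!\,m_b!}.
\]
The last fraction is at most $2^{2qn}n^{n/(\log n)^2}$. Sum over $m_a,m_b,v$.
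\end{proof}

\begin{lem}\label{lem:cap}
Let $Y$ be a geodesic partial cover of degree $n$ with $m_a=m\ge1$. There are at least $m!^{2g-1}/m$ elements $\phi\in\Hom(\Gamma,S_{n+m})$ such that the first $n$ tiles of $X_\phi$, with the gluings between them, form $Y$.
\end{lem}

\begin{proof}
Let $\Sigma_0$ be $\Sigma$ cut along $a$, with both boundary circles oriented along $a$. A numbered cover of $\Sigma_0$ is given by its two boundary monodromies $x,x'$ and an expression of $x^{-1}x'$ as a product of $g-1$ commutators. In particular, $x$ and $x'$ have the same sign.

The two sides of $\partial Y$ define permutations $\tau,\tau'$ of two sets of $m$ unglued sides. Cutting $Y$ along the whole preimage of $a$ gives a cover of $\Sigma_0$, and the newly cut curves contribute equally to the two signs. So $\tau$ and $\tau'$ have the same sign.

Choose bijections from the two sets of unglued sides to $[m]$, in $m!^2$ ways. They carry $\tau,\tau'$ to permutations $x,x'\in S_m$ of the same sign. By Lemma \ref{lem:comm}, at least $m!^{2g-3}/m$ numbered covers of $\Sigma_0$ have these boundary monodromies. Gluing such a cover to $Y$ by the chosen bijections gives an unbranched cover of $\Sigma$, from which all the choices can be recovered.
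\end{proof}

\subsection{Superexponentially rare covers}

A cover has at most $|A|^n$ colorings, so we may discard any event whose probability is superexponentially small.

\begin{lem}\label{lem:rare}
Fix $\delta>0$ and $1\ne\gamma\in\Gamma$. There is $c>0$ such that, for large $n$, each of the following events has probability at most $n^{-cn}$:
\begin{enumerate}
\item at least $\delta n$ points lie in $\langle a_1,b_1\rangle$-orbits of size less than $(\log n)^2$;
\item $\phi(\gamma)$ has at least $\delta n$ fixed points.
\end{enumerate}
\end{lem}

\begin{proof}
1. By Lemma \ref{lem:comm}, each value of $(\phi(a_1),\phi(b_1))$ has probability at most $p(n)/n!^2$. Suppose that the small orbits contain $w\ge\delta n$ points. There are at most $2^n$ choices for their union and $2^ww!$ choices for its partition into orbits. There are then at most $(\log n)^{4w}(n-w)!^2$ choices for the two permutations. So the probability is at most $\sum_{w\ge\delta n}p(n)4^n(\log n)^{4w}/w!$, which suffices.

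2. Each fixed point gives an essential closed edge path of bounded length in $X_\phi$, and such a path contains an essential simple cycle. Freely homotopic essential loops of bounded length stay within bounded distance of the same closed geodesic, since its length is at least the systole of $\Sigma$. They are therefore within bounded distance of each other. The vertex degrees are bounded, so for some $c_1>0$ we can choose $k=\lceil c_1n\rceil$ disjoint, pairwise non-homotopic, essential simple cycles of bounded length.

Cut along these cycles. Suppose that there are $N$ components, the $j$th having $n_j$ tiles and genus $g_j$. Additivity of the Euler characteristic gives $\sum_j(2g_j-2)=(2g-2)n-2k$. No component is a disc or an annulus. So the number $N_0$ of components of genus zero is at most $2k/3$.

The number of connected maps with $E$ edges and genus $h$ is at most $C^EE^{2h}$. Indeed, contracting a spanning tree and deleting a disjoint dual spanning tree leaves a map with one vertex and $2h$ edges. There are at most $(4h)^{2h}$ such maps. Each of the two trees is restored by a non-crossing system of chords, for which there are at most $C^E$ choices. After capping boundary circles, it follows that there are at most $n_j!\,C^{n_j}n_j^{2g_j}$ possibilities for the $j$th component, once its set of tile numbers is given.

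There are at most $C^n$ choices of $N$ and the lists $(n_j),(g_j)$. There are at most $(Ck)^k$ ways to glue the boundary circles. The components are unordered, which gives a factor $1/N!\le e^nn^{-N_0}$. Also $\prod_jn_j^2\le e^{2n}$, so
\[
\prod_jn_j^{2g_j}\le e^{2n}\,n^{(2g-2)n-2k+2N_0}.
\]
The number of $\phi$ is thus at most $C^nn!\,n^{(2g-2)n-k+2k/3}$. Dividing by $n!^{2g-1}$ bounds the probability by $C^nn^{-k/3}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Setup}

Let $\xi$ have law $\mu$. Let $S$ be a word ball for the side pairings, and put $B=A^S$ and $\zeta=\xi^S$. We call elements of $B$ \emph{labels}. For a side pairing or inverse side pairing $s$, labels $y,y'$ on the adjacent tiles $\gamma D,\gamma sD$ are \emph{compatible} if $y_{sw}=y'_w$ whenever $w,sw\in S$. Suppose that a labeling $\Psi$ is compatible on all adjacent pairs among the tiles $\gamma sD$, $s\in S$. Following a shortest word for each $s$ gives
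\begin{equation}\label{eq:decode}
\Psi(\gamma)=\big(\Psi(\gamma s)_1\big)_{s\in S}.
\end{equation}
The same holds for the tiles of a cover.

For a band, hexagon or arc $Q$, let $[Q]=\{\gamma:\gamma D^\circ\cap Q\ne\emptyset\}$. Let $\mu_Q$ be the law of $(\zeta_\gamma)_{\gamma\in[Q]}$, and let $H_Q$ be its entropy.

A \emph{decoration} $\kappa$ of a partial cover assigns an element of $B^{[P]}$ to each piece of type $P$. Thus a piece gives a label to each tile through which it passes. A seam of type $e$ is \emph{matched} if the pieces on its two sides induce the same element of $B^{[e]}$. Suppose that each $y\in B^{[e]}$ occurs on $n_{e,y}$ left sides of seams of type $e$. A uniformly random regluing matches all seams with probability
\begin{equation}\label{eq:match}
\prod_e\frac{\prod_yn_{e,y}!}{n_e!}
\end{equation}
if the right sides have the same counts, and with probability zero otherwise.

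We will use two observations in both halves of the proof. First, if a tile is covered by pieces and all seams crossing its interior are matched, then all these pieces give it the same label. Second, where the surface is covered by pieces, every uncut side of a tile passes through the interior of a piece $P$. If the decoration of $P$ lies in the support of $\mu_P$, then $P$ gives compatible labels to the tiles on the two sides.

\subsection{Part I: The lower bound}

\begin{prop}\label{prop:lower}
$\underline h(\mu)\ge f(\mu)$.
\end{prop}

\begin{proof}
We may assume that $f(\mu)>-\infty$. It suffices to treat a neighborhood $\cO$ defined by closeness of the marginals on $S$. Fix a large integer $k$. Put $m=\lfloor n/(k+1)\rfloor$ and $n_0=km$.

\emph{Step 1: a supply of partial covers.}
Let $U=[m]$. Consider the $\phi\in\Hom(\Gamma,S_{n_0})$ for which $U$ is a single $a_1$-cycle and the sets $Ub_1^j$, $0\le j<k$, partition $[n_0]$. There are $(m-1)!(n_0-m)!$ choices for $\phi(a_1)$ and $m!(n_0-m)!$ choices for $\phi(b_1)$. Each pair extends in at least $n_0!^{2g-3}/n_0$ ways, by Lemma \ref{lem:comm}.

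Cut $X_\phi$ along the closed lift of $a$ with vertex set $U$. The result is a geodesic partial cover $Y$ with $m_a=m$, and each $Y$ arises from at most $m$ homomorphisms. So the set $\mathcal Y_0$ of these partial covers satisfies
\begin{equation}\label{eq:supply}
|\mathcal Y_0|\ge n_0!^{2g-1}\binom{n_0}m^{-2}n_0^{-3}.
\end{equation}

For $i\in[n_0]$, let $\omega_i$ be the set of lines that $\pi_i$ maps to the cut. Every $k$th line crossed by a lift of $b$ belongs to $\omega_i$. The other leaves fall into finitely many orbits and are asymptotic to lifts of $b$ at both ends. So there is $J=J(k)$ such that every leaf segment longer than $J$ crosses a line of $\omega_i$. With this $J$, all pieces of $\omega_i$ are small, and the pieces of $Y$ cover $Y$.

Take $i$ uniform and independent of $\xi$, and let $\cE=\sigma(i)$. A given polygon $P$ is a piece of $\omega_i$ with probability $n_P/n_0$, and similarly for seams. Put the variable $(\zeta_\gamma)_{\gamma\in[P]}$ on each piece $P$. Together with $\cE$, this field generates the same $\sigma$-algebra as $\xi$. By Proposition \ref{prop:AR} and independence, its $f$-invariant given $\cE$ is $f(\mu)$. The mutual information across a seam $e$ is at least $H_e$. Lemma \ref{lem:pieces} and Proposition \ref{prop:forest} therefore give
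\begin{equation}\label{eq:bethe}
\sum_Pn_PH_P-\sum_en_eH_e\ge n_0f(\mu).
\end{equation}
Let $\mathcal Y$ be the union of the classes that meet $\mathcal Y_0$. Every member of $\mathcal Y$ is geodesic, is covered by its pieces, and satisfies \eqref{eq:bethe}.

\emph{Step 2: decorations.}
Fix a class in $\mathcal Y$. Call a decoration of its pieces \emph{typical} if, for each type $P$, it takes values in the support of $\mu_P$ and each value $y$ occurs $n_P\mu_P(y)$ times, up to an error of at most $n^{2/3}$. There are at least $\exp(\sum_Pn_PH_P-o(n))$ typical decorations.

For a typical decoration, each $y\in B^{[e]}$ occurs $n_e\mu_e(y)+O(n^{2/3})$ times on the left sides of type $e$, and likewise on the right sides. Changing the values on $O(n^{2/3})$ right sides makes the counts equal. By \eqref{eq:match}, a random regluing then leaves only $O(n^{2/3})$ seams unmatched with probability at least $\exp(-\sum_en_eH_e-o(n))$.

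By Lemma \ref{lem:uniform} and \eqref{eq:bethe}, there are at least
\begin{equation}\label{eq:pairsYk}
|\mathcal Y|\exp(n_0f(\mu)-o(n))
\end{equation}
pairs $(Y,\kappa)$ with $Y\in\mathcal Y$, with $\kappa$ typical, and with $O(n^{2/3})$ unmatched seams.

\emph{Step 3: closing up.}
Given such a pair, let $\Psi(i)\in B$ be the label given to tile $i$ by the piece containing its point above $o$. Typicality shows that the empirical law of $\Psi$ is within $o(1)$ of the law of $\zeta_1$. Each seam crosses boundedly many tiles, and each tile meets boundedly many pieces. By the two observations above, $\Psi$ is compatible across all but $O(n^{2/3})$ glued sides. Moreover, $Y$ and $\Psi$ determine $\kappa$ up to $e^{o(n)}$ possibilities.

Complete $Y$ by Lemma \ref{lem:cap}, and add at most $k$ disjoint copies of $\Sigma$ to reach degree $n$. Extend $\Psi$ by a fixed label on the new tiles, and put $\psi(i)=\Psi(i)_1$. By \eqref{eq:decode}, we have $\psi_i|_S=\Psi(i)$ for all but $Cn/k+o(n)$ values of $i$, where $C$ depends only on $S$ and $g$. So $\psi$ is an $\cO$-microstate if $k$, and then $n$, is large.

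The resulting pair $(\phi,\psi)$ determines $Y$ and the cap. It determines $\Psi$ up to $\exp(o_{1/k}(1)n+o(n))$ possibilities. Combining \eqref{eq:supply}, \eqref{eq:pairsYk} and Lemma \ref{lem:cap} gives
\[
\sum_{\phi\in\Hom(\Gamma,S_n)}Z(\phi,\cO)\ge(n_0!\,m!)^{2g-1}\exp\big(n_0f(\mu)-o_{1/k}(1)n-o(n)\big).
\]
Finally, $n_0!\,m!=n!\exp(-o_{1/k}(1)n+o(n))$. Divide by $|\Hom(\Gamma,S_n)|\le p(n)n!^{2g-1}$, let $n\to\infty$, and then let $k\to\infty$.
\end{proof}

\subsection{Part II: The upper bound}

Fix $\rho>0$, and take $S$ to contain every $\gamma$ with $d(o,\gamma o)\le2\rho$. Let $\omega$ contain each line independently with probability $q$. There are countably many leaves, and each half-leaf crosses infinitely many lines, so Lemma \ref{lem:pieces} applies almost surely.

Given $J$, consider the convex forest of small pieces of $\omega$. Let $\nu_P$ and $\nu_e$ be the probabilities that $P$ is one of its pieces and that $e$ is one of its seams. Put
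\[
F(q,J)=\sum_{P\bmod\Gamma}\nu_PH_P-\sum_{e\bmod\Gamma}\nu_eH_e .
\]

\begin{lem}\label{lem:markov}
$\limsup_{J\to\infty}F(q,J)\le f_\rho(\mu)+Cq$, where $C$ does not depend on $q$.
\end{lem}

\begin{proof}
Let $\cE=\sigma(\omega)$. Given $\omega$, let $\kappa$ be the following Markov field on the forest. The variable $\kappa_P$ has law $\mu_P$. The two pieces at a seam $e$ agree on $[e]$, and the two sides of the seam are independent given these common labels. Different trees are independent. These conditions are consistent and determine the law, so the joint law of $(\omega,\kappa)$ is invariant. We have $\iota_e=H_e$ on every seam. Proposition \ref{prop:forest} gives $f(\kappa\,|\,\cE)=F(q,J)$.

Let $M$ be the number of pieces of $\omega$, small or not, that meet $D^\circ$. Then $M-1$ is the number of arcs of $\omega$ crossing $D^\circ$. Far out in each spike of an ideal triangle, distinct lines cross at bounded intervals. So the sides of the hexagon of $\omega$ in that triangle have finite expected length. There are finitely many orbits of triangles, every arc is a side of a hexagon, and $|[e]|\le C(1+\mathrm{length}(e))$. Invariance of the law of $\omega$ then gives $\E M<\infty$.

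Let $\mathcal B_J$ be the event that $D^\circ$ meets a piece that is not small. By dominated convergence,
\begin{equation}\label{eq:tail}
\PP(\mathcal B_J)\le\E[M;\mathcal B_J]\longrightarrow0\qquad(J\to\infty).
\end{equation}
Call $\gamma$ \emph{clean} if, for every $s\in S$, the tile $\gamma sD$ is disjoint from the lines of $\omega$ and its interior meets only small pieces. The probability $\beta$ that $1$ is not clean is at most $Cq+|S|\PP(\mathcal B_J)$.

Define a process $\xi^*$ as follows. If $\gamma o$ lies in a small piece, let $\xi^*_\gamma$ be the coordinate at $1$ of the label that this piece gives to $\gamma D$. Otherwise let $\xi^*_\gamma$ be a fixed element of $A$. If $\gamma$ is clean, then all pieces give $\gamma D$ the same label, and by \eqref{eq:decode} this label is $(\xi^*_{\gamma s})_{s\in S}$. In particular, when $1$ is clean, the conditional law of $\xi^*|_S$ given $\cE$ is the marginal of $\mu$ on $S$. So \eqref{eq:trunc} gives
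\[
f(\xi^*\,|\,\cE)\le f_\rho(\xi^*\,|\,\cE)\le f_\rho(\mu)+C\beta .
\]

Let $\vartheta_\gamma$ be a dummy value if $\gamma$ is clean. Otherwise let it be the list of labels given to $\gamma D$ by small pieces. Outside $\mathcal B_J$, all entries of the list $\vartheta_1$ are equal. Hence
\[
H(\vartheta_1\,|\,\cE)\le\big(\beta+\E[M;\mathcal B_J]\big)\log|B| .
\]
Given $\cE$, the fields $\kappa$ and $\xi^*\vee\vartheta$ determine each other. By Proposition \ref{prop:AR} and \eqref{eq:trunc},
\[
F(q,J)=f(\xi^*\vee\vartheta\,|\,\cE)\le f(\xi^*\,|\,\cE)+H(\vartheta_1\,|\,\cE).
\]
Let $J\to\infty$ and use \eqref{eq:tail}.
\end{proof}

We next imitate $\omega$ on a finite cover. Let $K\subset\HH$ be a closed disc about $o$, and let $T$ be a set of edges of $X_\phi$. The \emph{view from $i$} records two things: which edges of the tiling that meet $K$ are mapped into $T$ by $\pi_i$, and the colors $\psi(i\gamma)$ for $\gamma o\in K$. The \emph{ideal view} records which of these edges lie on lines of $\omega$, together with the colors $\xi_\gamma$, with $\xi$ independent of $\omega$.

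\begin{lem}\label{lem:cut}
Given $q$, $K$ and $\delta>0$, there are a neighborhood $\cO$ of $\mu$ and $c>0$ such that the following holds for large $n$. For all $\phi$ outside a set of probability $n^{-cn}$, and every $\cO$-microstate $\psi$, there is a forest $T$ in the preimage of $a\cup b$ with these properties:
\begin{enumerate}
\item $T$ has at most $2qn$ edges and at most $n/(\log n)^2$ components;
\item the law of the view from a uniform $i\in[n]$ is within $\delta$, in total variation, of the law of the ideal view.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\delta'>0$ be small in terms of $q,K,\delta$. Choose an integer $r$ with $(1-q)^r<\delta'$. Choose a disc $K'\supset K$ containing the vertices $b_1^j\tilde p$, $0\le j\le r$, which lie on distinct lines. Let $\Lambda$ be a large integer. Divide each $a_1$-cycle of length at least $\Lambda$ into \emph{blocks} of between $\Lambda$ and $2\Lambda$ consecutive edges. Select each block independently with probability $q$.

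We claim that for all but a fraction $O_{K'}(1/\Lambda)$ of the $i$, the following holds. For each line, its edges meeting $K'$ are mapped by $\pi_i$ into a single block, and distinct lines are mapped into distinct blocks. There are at most $n/\Lambda$ block endpoints, and they account for a fraction $O_{K'}(1/\Lambda)$. Any other failure comes from a short cycle or from two lines sharing a block. In both cases $i$ is fixed by a non-identity element $\gamma a_1^j\gamma'^{-1}$, with $|j|\le2\Lambda$ and with $\gamma,\gamma'$ in a finite set depending on $K'$. Applying Lemma \ref{lem:rare}(2) to these finitely many elements proves the claim outside a set of probability $n^{-cn}$.

For each $i$ satisfying the claim, the selected edges seen in $K'$ have exactly the ideal law. Each block affects boundedly many views, so the frequency of any given view has variance $O(1/n)$. Take $\Lambda$ large and $\cO$ small. Then there is a selection $T_0$ for which the law of the view in $K'$ is within $\delta'$ of the ideal law. In particular, $T_0$ has at most $(q+\delta')n$ edges. Also, all but $2\delta'n$ vertices are within graph distance $r$ of $T_0$.

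Delete the selected edges in $\langle a_1,b_1\rangle$-orbits of size less than $(\log n)^2$. By Lemma \ref{lem:rare}(1), we may assume that there are at most $\delta'n$ of them. Delete also one edge from each fully selected cycle. This leaves a forest $T_1$ with at most $n/\Lambda$ components.

In each orbit that meets $T_1$, give every vertex outside $T_1$ an edge leading one step closer to $T_1$. This extends $T_1$ to a spanning forest of these orbits with the same number of components. Choose at most $n/\Lambda$ further edges that complete it to a spanning tree in each orbit. Let $T$ consist of $T_1$, these further edges, and the paths from their endpoints down to $T_1$. Then $T$ is a forest with at most one component in each large orbit.

Each added path has at most $r$ edges starting at vertices within distance $r$ of $T_1$. In total, the paths have at most $2\delta'n$ other edges. So $T$ differs from $T_0$ in at most $3\delta'n+(2r+2)n/\Lambda\le4\delta'n$ edges, for $\Lambda$ large. This changes $O_K(\delta'n)$ of the views in $K$. Both properties follow if $\delta'$ is small enough.
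\end{proof}

\begin{prop}\label{prop:upper}
$\overline h(\mu)\le f(\mu)$.
\end{prop}

\begin{proof}
Fix $q$. By \eqref{eq:tail} and Lemma \ref{lem:markov}, we can choose $J$ with $\PP(\mathcal B_J)<q/2$ and $F(q,J)\le f_\rho(\mu)+o_q(1)$. Take $K$ so large that the view determines the following data: which of the chosen representatives occur as pieces or seams, the $S$-names of the tiles that they cross, and whether $D^\circ$ meets a small piece. Apply Lemma \ref{lem:cut} with $\delta<q/2$. The exceptional homomorphisms contribute at most $|A|^nn^{-cn}$ to $\E Z(\phi,\cO)$.

For every other $\phi$ and every $\cO$-microstate $\psi$, choose a forest $T$ as in the lemma, with no isolated vertices. Let $Y$ be $X_\phi$ cut along $T$. Then $m_a+m_b$ is the number of edges of $T$, and $v$ is its number of vertices. So $Y$ belongs to the set counted in Lemma \ref{lem:total}, and this set is a union of classes.

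Decorate each piece of $Y$ by the $S$-names of the tiles through which it passes. Every seam is matched by this decoration $\kappa$. By property 2 of Lemma \ref{lem:cut}, for all types and all values $y$,
\begin{equation}\label{eq:stats}
\#\{\text{pieces of type }P\text{ decorated by }y\}=(\nu_P\mu_P(y)+O(\delta))n,\qquad
n_{e,y}=(\nu_e\mu_e(y)+O(\delta))n .
\end{equation}
Also, the interiors of all but $qn$ tiles meet a piece.

We bound the number of $(\phi,\psi)$ that give the same $(Y,\kappa)$. Cutting along a tree with $m$ edges creates one boundary circle with $2m$ sides. The original gluing is a non-crossing matching of these sides, and there are at most $4^m$ such matchings. So there are at most $4^{2qn}$ choices of $\phi$. The decoration determines $\psi$ on every tile whose interior meets a piece, which leaves at most $|A|^{qn}$ choices of $\psi$.

It remains to count the pairs $(Y,\kappa)$. Fix a class. The number of decorations of its pieces that satisfy \eqref{eq:stats} is at most
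\[
\exp\Big(n\sum_P\nu_PH_P+o_\delta(1)n+o(n)\Big).
\]
By \eqref{eq:match}, for each of them a random regluing matches every seam with probability at most
\[
\exp\Big(-n\sum_e\nu_eH_e+o_\delta(1)n+o(n)\Big).
\]
So, by Lemma \ref{lem:uniform}, the members of the class have on average at most $\exp(nF(q,J)+o_\delta(1)n+o(n))$ fully matched decorations satisfying \eqref{eq:stats}. This bound is the same for every class. We can therefore sum over all classes with Lemma \ref{lem:total}, and divide by $|\Hom(\Gamma,S_n)|\ge n!^{2g-1}$, to obtain
\[
\overline h(\mu)\le F(q,J)+o_q(1)+o_\delta(1)\le f_\rho(\mu)+o_q(1)+o_\delta(1).
\]
Let $\delta\to0$, then $q\to0$, and finally $\rho\to\infty$, using \eqref{eq:trunc}.
\end{proof}

Propositions \ref{prop:lower} and \ref{prop:upper} prove Theorem \ref{thm:main}.

\subsection{Proof of Corollary \ref{cor:apps}}

The empirical measures $\frac1n\sum_i\delta_{\psi_i}$ lie in the compact space of invariant measures on $A^\Gamma$. The maximum in part 1 is attained because $f$ is upper semicontinuous. Restricting the sum to microstates near a maximizer, and applying Theorem \ref{thm:main}, gives the lower bound. For the upper bound, fix $\varepsilon>0$. By Theorem \ref{thm:main} and continuity of $V$, every invariant measure has a neighborhood whose contribution has exponential rate at most the maximum plus $\varepsilon$. Finitely many such neighborhoods cover the space.

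For part 2, fix $\cO$. Approximate the factor map by a rule that reads finitely many coordinates and whose output has law in $\cO$. Apply this rule to independent variables indexed by $[n]$. By Lemma \ref{lem:rare}(2) and Chebyshev's inequality, the result is an $\cO$-microstate with probability tending to one. Hence $\liminf_n\E Z(\phi,\cO)\ge1$, and Theorem \ref{thm:main} gives $f(\mu)\ge0$. \qed

\end{document}
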